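\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\cL}{\mathcal L}
\newcommand{\UC}{\mathrm{UC}}\newcommand{\one}{\mathbf 1}
\newcommand{\I}{\mathrm i}\newcommand{\dx}{\mathrm d}
\newcommand{\sS}{\mathsf S}\newcommand{\sN}{\mathsf N}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\title{Backward uniqueness for the KPZ fixed point\\ and the domains of attraction of KPZ growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the law of the KPZ fixed point at a single positive time determines the law of its initial condition. The initial law can be any probability measure on the state space, with no moment assumption. We deduce a converse to the limit theorems for exponential last passage percolation with boundary: for an arbitrary random boundary, if the rescaled passage times converge to a process of at most linear growth, then the rescaled boundary converges too. This identifies the exact domain of attraction of the stationary Airy process, whose marginals are the Baik--Rains distributions, and of every other such limit. It also puts the KPZ subclasses in bijection with the diffusively self-similar initial laws. The main step is to construct a measure-determining family of observables whose expectations are analytic in time, uniformly over all initial conditions.
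\end{abstract}

\section{Introduction}

\subsection{Exponential LPP with a general two-sided boundary}

Place independent rate $1$ exponential weights on $\Z_{>0}^2$. Let $L_{p\to q}$ be the largest weight of an up-right path from $p$ to $q$, with $L_{p\to q}=-\infty$ if there is no such path. For $i\ge1$ put $p_i=(i,1)$ and $p_{-i}=(1,i)$. A \emph{boundary} is a random function $b:\Z\setminus\{0\}\to[-\infty,\infty)$ that is independent of the weights. The last passage percolation (LPP) with boundary $b$ is
\begin{equation}\label{E:LPP}
L^b_{m,n}=\max_{i\ne0}\big\{b(i)+L_{p_i\to(m,n)}\big\}.
\end{equation}
This covers any number of extra rows and columns, with any weights independent of the bulk. One takes for $b(i)$ and $b(-i)$ the passage times to $(i,0)$ and $(0,i)$.

\subsection{Background: the Pr\"ahofer--Spohn picture}

The limit fluctuations of a model in the Kardar--Parisi--Zhang (KPZ) class depend on its initial or boundary data. Pr\"ahofer and Spohn \cite{PS02} conjectured the form of this dependence for the totally asymmetric simple exclusion process (TASEP) with two-sided Bernoulli data. The stationary case, which produces the Baik--Rains distribution \cite{BR00}, was proved in \cite{FS06} and extended to the process level in \cite{BFP10}. Ben Arous and Corwin \cite{BC11} finished the proof of the conjecture and asked what happens for a critical boundary of several rows and columns. Emrah, Ferrari and Liu \cite{EFL25} answered this with a new family of limit laws.

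Behind these works lies the question of which limits can occur and which data lead to each of them. The classes of data that share a limit are called the KPZ \emph{subclasses} \cite{Cor12}. Sufficient conditions for belonging to a subclass are known in great generality \cite{CLW16,CFS18,QR19,MQR21,DV21}. If the rescaled data converge to a profile $h$ and obey a growth bound, then the fluctuations converge to the KPZ fixed point $h_t$ started from $h$.

\subsection{The converse problem}

We prove that convergence of the data is also necessary (Theorem~\ref{thm:cont}). For example, the stationary Airy process can only arise from a boundary that converges to Brownian motion.

Such a converse requires that two different initial laws never evolve into the same law. This is our main result, Theorem~\ref{thm:BU}. It is a statement about mixtures, so it does not follow from being able to tell deterministic initial conditions apart. It also has no pathwise counterpart. Gr\"afner, Gubinelli and Perkowski \cite{GGP26} showed that, in the stationary KPZ fixed point, no nonconstant observable of the initial slope is a function of the slope at a later time. To our knowledge, neither Theorem~\ref{thm:BU} nor the necessity part of Theorem~\ref{thm:cont} was known, even for the stationary limit.

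\subsection{Analyticity in time}

Two laws that agree at one time agree at all later times. If expectations are analytic in time, the laws agree at earlier times as well. This route to backward uniqueness is classical for parabolic equations \cite{Yos59}. For a fixed deterministic initial condition, Quastel and Remenik \cite{QR22} observed that the finite-dimensional distributions of the KPZ fixed point are analytic.

The difficulty is to average over the initial condition. For a profile of height $M$, the natural bound on the Fredholm determinant at complex times is $e^{CM^3}$. This is not integrable even for Brownian data. We overcome the problem in three steps.
\begin{enumerate}
\item We consider the probability that $h_t$ lies below a Lipschitz barrier $g$ on the whole line. At complex times we bound it by a product of local factors. A place where $h-g$ reaches a large height $M$ contributes $e^{CM^3}$ (Section~\ref{S:det}).
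\item At real times the same place contributes $e^{-cM^3}$, by a lower tail estimate of Ganguly and Hegde \cite{GH23}. The exponents match, so interpolation removes these factors near the real axis (Section~\ref{S:barrier}).
\item A loss remains from long stretches where $h$ is close to $g$. We remove it by making the barrier random (Section~\ref{S:random}).
\end{enumerate}
The outcome is a bound that does not depend on $h$ (Theorem~\ref{thm:an}).

\subsection{Notation}

Let $\overline\UC$ be the set of upper semicontinuous functions $\R\to[-\infty,\infty]$, with the hypograph topology. Thus $f_n\to f$ if, for each $x$, we have $\limsup f_n(x_n)\le f(x)$ for all sequences $x_n\to x$ and $f_n(x_n)\to f(x)$ for at least one of them. This space is compact and metrizable. Its Borel sets are generated by the maps $f\mapsto\sup_Kf$, where $K$ is a compact interval.

The state space of the KPZ fixed point \cite{MQR21} is
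\[
\UC=\{h\in\overline\UC:\ h\not\equiv-\infty,\ h(x)\le C(1+|x|)\text{ for some }C<\infty\}.
\]
For a random element of $\UC$, the constant $C$ may be random. Let $\cL$ be the directed landscape \cite{DOV22}, always independent of the initial condition. By \cite{NQR20}, the KPZ fixed point is
\begin{equation}\label{E:var}
h_t(x)=\sup_{y\in\R}\{h(y)+\cL(y,0;x,t)\},\qquad t>0.
\end{equation}
It is a Markov process on $\UC$, and $h_t$ is continuous for $t>0$.

We write $\|\cdot\|_1$ for the trace norm and $p_s(z)=(4\pi s)^{-1/2}e^{-z^2/(4s)}$ for the heat kernel. Unnumbered constants $C,c>0$ may change from line to line. The results we quote are stated in Appendix~\ref{A}.

\section{Main results}

\subsection{Backward uniqueness}

\begin{thm}\label{thm:BU}
Let $h$ and $h'$ be random elements of $\UC$, and let $t>0$.
\begin{enumerate}
\item[(i)] If $h_t$ and $h'_t$ have the same law, then $h$ and $h'$ have the same law.
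\item[(ii)] If $h_t-h_t(0)$ and $h'_t-h'_t(0)$ have the same law, then $\Pb(h\in A)=\Pb(h'\in A)$ for every Borel set $A\subset\UC$ that is invariant under adding constants.
\end{enumerate}
\end{thm}

The proof is in Section~\ref{S:BU}. Let $B$ be a standard two-sided Brownian motion. The increments of $\sqrt2B$ are invariant \cite{MQR21}. So part (ii) shows that the KPZ fixed point cannot reach this equilibrium in finite time from any other initial law.

\subsection{A continuity theorem}

Let $b_N$ be any sequence of boundaries. Put $c_N=2^{5/6}N^{1/3}$ and
\begin{equation}\label{E:scale}
f_N(i/c_N^2)=\frac{b_N(i)-2|i|}{(16N)^{1/3}},\qquad
H_N(x)=\frac{L^{b_N}_{N+x(2N)^{2/3},\,N-x(2N)^{2/3}}-4N}{(16N)^{1/3}}.
\end{equation}
Here $i\in\Z\setminus\{0\}$, lattice coordinates are rounded down, and $f_N=-\infty$ at all other points. Let $H_N^R$ be defined like $H_N$, with the maximum in \eqref{E:LPP} restricted to $|i|\le Rc_N^2$. We consider tightness of the exit point,
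\begin{equation}\label{E:exit}
\lim_{R\to\infty}\limsup_{N\to\infty}\Pb\big(H_N(x)\ne H_N^R(x)\big)=0\quad\text{for all }x\in\R,\tag{E}
\end{equation}
and the usual growth condition,
\begin{equation}\label{E:growth}
\lim_{K\to\infty}\limsup_{N\to\infty}\Pb\big(f_N(y)>K(1+|y|)\text{ for some }y\big)=0.\tag{G}
\end{equation}
Convergence of $H_N$ always refers to finite-dimensional distributions. Convergence of $f_N$ is in law on $\overline\UC$. A real-valued process $X$ has \emph{at most linear growth} if $\sup_{k\in\Z}X(k)/(1+|k|)<\infty$ almost surely.

\begin{thm}\label{thm:cont}\
\begin{enumerate}
\item[(i)] Suppose that $H_N$ converges to a process $X$ of at most linear growth. Then $f_N$ converges to a random element $h$ of $\UC$, condition \eqref{E:exit} holds, and $X$ has the finite-dimensional distributions of $h_1$.
\item[(ii)] Suppose that $f_N$ converges to a random element $h$ of $\UC$, and that \eqref{E:exit} or \eqref{E:growth} holds. Then $H_N$ converges to $h_1$.
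\end{enumerate}
\end{thm}

Part (i) makes no assumption on the boundaries. Part (ii) is the known direction, and we include its short proof for completeness. The theorem and the corollaries below are proved in Section~\ref{S:cont}.

\subsection{Domains of attraction and subclasses}

\begin{cor}\label{cor:domain}
Let $h$ be a random element of $\UC$. Then $H_N$ converges to $h_1$ if and only if $f_N$ converges to $h$ and \eqref{E:exit} holds. Under \eqref{E:growth}, condition \eqref{E:exit} can be dropped.
\end{cor}

For $h=\sqrt2B$ this is the domain of attraction of the stationary Airy process. The narrow wedge and $h=0$ give the Airy$_2$ and Airy$_1$ cases, and $h=\sqrt2\sigma B$ gives the family of \cite{CFS18}. If $h/\sqrt2$ consists of two independent Brownian last passage processes, one on each half-line, we obtain the thick boundary limit in Theorem~2.6 of \cite{EFL25}.

Call $h$ \emph{self-similar} if $a^{-1}h(a^2\,\cdot)$ has the same law as $h$ for all $a>0$.

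\begin{cor}\label{cor:sub}
Consider the limits of $H_N$ that have at most linear growth and come from a boundary not depending on $N$. The map $h\mapsto h_1$ is a bijection from the self-similar laws on $\UC$ onto the laws of these limits.
\end{cor}

\begin{cor}\label{cor:TASEP}
Let $h^\epsilon_t$ be the $1{:}2{:}3$ rescaled TASEP height function of \cite{MQR21}. Suppose that the random initial data satisfy $h_0^\epsilon(0)=0$ and the analogue of \eqref{E:growth}. Then, as $\epsilon\to0$, the finite-dimensional distributions of $h_1^\epsilon$ converge if and only if $h_0^\epsilon$ converges in law.
\end{cor}

\begin{rem}
The height at a single point would not suffice. Let $\eta$ be the sign of $B(1)-B(-1)$ and put $h(y)=\sqrt2B(\eta y)$. Then $h$ is not Brownian. By the reflection symmetry of $\cL$, however, $h_1(0)$ has the Baik--Rains distribution.
\end{rem}

\subsection{Uniform analyticity}

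Fix $\gamma\ge1$ and put $\rho(x)=\gamma|x|$. Let $\mathcal G$ be the set of Lipschitz functions $g$ such that $g-\rho$ is bounded. For $h\in\UC$ and $g\in\mathcal G\cup\{+\infty\}$ define
\begin{equation}\label{E:Phi}
Z(h)=\sum_{i\in\Z}\exp\Big(\sup_{x\in\R}\{h(x)-\rho(x)-|x-i|\}\Big)\in(0,\infty],\qquad
\Phi_g(h)=\one_{\{h\le g\}}e^{-Z(h)}.
\end{equation}

\begin{thm}\label{thm:an}
For each $g\in\mathcal G\cup\{+\infty\}$ and $t_0>0$ there is a complex disc centered at $t_0$ with the following property. For every $h\in\UC$, the function $t\mapsto\E\,\Phi_g(h_t)$ extends holomorphically to this disc, with modulus at most $1$.
\end{thm}

The proof occupies Sections~\ref{S:det} and~\ref{S:an}.

\section{The Fredholm determinant at complex times}\label{S:det}

Fix $t_0>0$ and $\Gamma\ge1$, and let $\D=\{t\in\mathbb C:|t-t_0|<t_0/2\}$. All constants in this section depend only on $t_0$ and $\Gamma$. Let $g:\R\to\R$ be $\Gamma$-Lipschitz, let $Y\subset X\subset\R$ be finite and nonempty, and let $h:Y\to\R$. We study
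\begin{equation}\label{E:F}
F(t)=\Pb\big(h(y)+\cL(y,0;x,t)\le g(x)\text{ for all }y\in Y,\ x\in X\big).
\end{equation}

We cut the line into blocks that are long where $h-g$ is large. For a parameter $\kappa\in(0,1/2]$, set
\begin{equation}\label{E:ell}
r_y=\sqrt{(h(y)-g(y))_+},\qquad \ell(x)=\max\Big\{1,\ \max_{y\in Y}(r_y-\kappa|x-y|)\Big\}.
\end{equation}
The function $\ell$ is $\kappa$-Lipschitz, so $x\mapsto x+\ell(x)$ is an increasing bijection of $\R$. Define $(a_i)_{i\in\Z}$ by $a_0=0$ and $a_{i+1}=a_i+\ell(a_i)$. Write $I_i=[a_i,a_{i+1})$, $\ell_i=\ell(a_i)$ and $g_i=g(a_i)$. Then
\begin{equation}\label{E:slow}
\ell_i/2\le\ell(x)\le2\ell_i\quad\text{for }x\in[a_i,a_{i+1}].
\end{equation}
For each block that meets $Y$, put
\[
\mu_i=\max_{Y\cap I_i}(h-g)\le4\ell_i^2,\qquad s_i=\min\{1,e^{2\mu_i}\}.
\]

\begin{prop}\label{P:det}
There are $\kappa$ and $C$ such that $F$ extends holomorphically to $\D$, and on $\D$
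\[
\log|F(t)|\le C\sum_{i:\,I_i\cap Y\neq\emptyset}\Big(s_i+\min\big\{\ell_i^6,\ s_ie^{C\ell_i^3}\big\}\Big).
\]
\end{prop}

The value of $\kappa$ is chosen in Lemma~\ref{L:far}. The constants introduced before that choice do not depend on $\kappa$.

\subsection{Contours and weights}

Let $\mathcal C(v_0,\theta)$ be the upward contour formed by the rays $v_0+re^{\pm\I\theta}$, $r\ge0$. For $t\in\D$ and $\theta\in[\pi/4,\pi/3]$ we have $|\arg t|<\pi/6$, and so $\Re(te^{\pm3\I\theta})\le-c$. By Young's inequality, there are $C_0,\varepsilon>0$ such that
\begin{equation}\label{E:cubic}
\Re(tv^3/3)\le C_0v_0^3-4\varepsilon|v|^3\quad\text{for }v_0>0,\ v\in\mathcal C(v_0,\theta).
\end{equation}
Hence the function
\begin{equation}\label{E:A}
A_x(u)=\frac1{2\pi\I}\int_{\mathcal C(v_0,\theta)}e^{tv^3/3+xv^2-uv}\,\dx v,\qquad x,u\in\R,
\end{equation}
does not depend on $v_0$ or $\theta$. Fubini's theorem gives $p_s*A_x=A_{x+s}$, with absolutely convergent integrals.

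Define
\[
\varphi(z)=2z+\varepsilon^{-1/2}z_+^{3/2},\qquad e_v(z)=e^{vz-\varphi(z)}.
\]
The map $v\mapsto e_v\in L^2(\R)$ is holomorphic for $\Re v>2$. Since $az-\varepsilon^{-1/2}z^{3/2}\le4\varepsilon a^3/27$ for $a,z\ge0$, we have
\begin{equation}\label{E:ev}
\|e_v\|\le e^{\varepsilon|v|^3}\quad\text{for }\Re v\ge3.
\end{equation}
Let $T(x,b)$ be the operator on $L^2(\R)$ with kernel $e^{-\varphi(z)}A_x(b-z-w)e^{-\varphi(w)}$. Writing $e_v\otimes e_v$ for the kernel $e_v(z)e_v(w)$, we have for $v_0\ge3$
\begin{equation}\label{E:T}
T(x,b)=\frac1{2\pi\I}\int_{\mathcal C(v_0,\theta)}e^{tv^3/3+xv^2-bv}\,e_v\otimes e_v\,\dx v.
\end{equation}
Therefore $T(x,b)$ is a holomorphic trace class valued function of $t\in\D$, and
\begin{equation}\label{E:Tbound}
\|T(x,b)\|_1\le\int_{\mathcal C(v_0,\theta)}\exp\big(C_0v_0^3-2\varepsilon|v|^3+x\Re(v^2)+|b||v|\big)\,|\dx v|.
\end{equation}

\subsection{Block form of the determinant}

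In this subsection $t$ is real. Consider the spaces
\[
\mathcal H_Y=\bigoplus_{y\in Y}L^2((-\infty,h(y)]),\qquad \mathcal H_X=\bigoplus_{x\in X}L^2((g(x),\infty)).
\]
Let $P_Y$ act on $\mathcal H_Y$ with kernel $P_Y(y,z;y',z')=\one_{y<y'}\,p_{y'-y}(z-z')$, and define $P_X$ on $\mathcal H_X$ in the same way. Both are nilpotent. Also let
\[
G(y,z;x,w)=A_{x-y}(w-z),\qquad G'(x,w;y,z)=A_{y-x}(w-z).
\]

In Theorem~\ref{A:MQR}, expand the hitting event by inclusion--exclusion over subsets of $Y$, and use $p_s*A_x=A_{x+s}$. The kernel becomes
\[
-P_X+\sum_{k\ge0}G'(-P_Y)^kG=-P_X+G'(I+P_Y)^{-1}G.
\]
After the polynomial conjugation described in that theorem, $P_X$ is trace class and $\det(I+P_X)=1$. By \eqref{E:A}, $G$ and $G'$ are trace class with or without the polynomial weights. We can thus factor out $I+P_X$ and remove the conjugation, which gives
\begin{equation}\label{E:det1}
F(t)=\det\big(I-(I+P_X)^{-1}G'(I+P_Y)^{-1}G\big).
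\end{equation}

Now attach a copy of $L^2(\R)$ to each block that meets $Y$, and separately to each block that meets $X$. Define
\[
E^-_Y(i,z;y,z')=\one_{y\in I_i}\,p_{y-a_i}(z-z'),\qquad E_Y^+(y,z;i,z')=\one_{y\in I_i}\,p_{a_{i+1}-y}(z-z'),
\]
where $p_0$ is the identity. Define $E_X^\pm$ likewise. Then $G=E_Y^+\mathbf GE_X^-$ and $G'=E_X^+\mathbf G'E_Y^-$, where
\[
\mathbf G_{ij}(z,w)=A_{a_j-a_{i+1}}(w-z),\qquad \mathbf G'_{ji}(w,z)=A_{a_i-a_{j+1}}(w-z).
\]
On the blocks of $Y$ and of $X$ we use the respective weights
\[
W_i(z)=s_i^{-1}e^{\varphi(z-g_i)},\qquad W_j'(w)=e^{\varphi(g_j-w)}.
\]
The operators $WE_Y^-$, $E_Y^+W$, $W'E_X^-$ and $E_X^+W'$ are bounded, because the heat kernel has Gaussian decay. Up to translations and reflections of the variables,
\begin{equation}\label{E:GT}
\begin{aligned}
W_i^{-1}\mathbf G_{ij}(W'_j)^{-1}&=s_i\,T(a_j-a_{i+1},\,g_j-g_i),\\
(W'_j)^{-1}\mathbf G'_{ji}W_i^{-1}&=s_i\,T(a_i-a_{j+1},\,g_j-g_i).
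\end{aligned}
\end{equation}

Put $Q=E_Y^-(I+P_Y)^{-1}E_Y^+$ and $Q'=E_X^-(I+P_X)^{-1}E_X^+$. For a constant $\lambda$ fixed in \eqref{E:lambda}, let $\Lambda_0=0$ and $\Lambda_{i+1}-\Lambda_i=\lambda\ell_i^3$. Set
\[
\widetilde Q_{ij}=e^{\Lambda_i-\Lambda_{j+1}}W_iQ_{ij}W_j,\qquad
\widetilde G_{ij}=e^{\Lambda_{i+1}-\Lambda_j}W_i^{-1}\mathbf G_{ij}(W_j')^{-1}.
\]
Define $\widetilde Q'$ and $\widetilde G'$ from $Q'$ and $\mathbf G'$ in the same way, with $W$ and $W'$ exchanged. The scalar factors cancel in a cyclic product. So \eqref{E:det1} and the cyclic property of the determinant give
\begin{equation}\label{E:det2}
F(t)=\det\big(I-\widetilde Q'\widetilde G'\widetilde Q\widetilde G\big).
\end{equation}
By \eqref{E:GT}, the right-hand side is holomorphic in $\D$. It is the required extension of $F$.

\subsection{The hitting operators}

\begin{lem}\label{L:Q}
There is $C_1$ such that $\|\widetilde Q\|\le1$ and $\|\widetilde Q'\|\le1$ whenever $\lambda\ge C_1+1$.
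\end{lem}

\begin{proof}
For a Brownian path with transition density $p_s$, let $\chi_i$ be the indicator that it lies at or below $h(y)$ at some $y\in Y\cap I_i$. Expand $(I+P_Y)^{-1}$ and sum over the subsets of $Y$ inside each block. We find that $Q_{ij}=0$ for $j<i$. For $j\ge i$, the kernel $Q_{ij}$ is the transition density from time $a_i$ to time $a_{j+1}$, weighted by
\[
\chi_i\quad\text{if }j=i,\qquad\qquad -\chi_i\chi_j\prod_{i<k<j}(1-\chi_k)\quad\text{if }j>i.
\]
In particular, for $j>i$ the kernel $|Q_{ij}|$ is bounded pointwise by that of $Q_{ii}\,p_{a_j-a_{i+1}}\,Q_{jj}$.

On $Y\cap I_i$ we have $h\le H:=g_i+\Gamma\ell_i+\mu_i$. The reflection principle gives
\[
0\le Q_{ii}(z,z')\le p_{\ell_i}(d),\qquad d=\max\{|z-z'|,\ z+z'-2H\}.
\]
Both $z-H$ and $z'-H$ are at most $d$. Using $\mu_i\le4\ell_i^2$ and Young's inequality, we get
\[
\log W_i(z)\le2(\mu_i)_++2(\Gamma\ell_i+d)+\varepsilon^{-1/2}(4\ell_i^2+\Gamma\ell_i+d)^{3/2}\le C\ell_i^3+\frac{d^2}{16\ell_i}.
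\]
The same bound holds for $z'$. So the kernels of $W_iQ_{ii}$, $Q_{ii}W_i$ and $W_iQ_{ii}W_i$ are at most $e^{C_1\ell_i^3}p_{2\ell_i}(z-z')$. These three operators therefore have norm at most $e^{C_1\ell_i^3}$.

For $\lambda\ge C_1+1$ it follows that $\|\widetilde Q_{ij}\|\le e^{-(j-i+1)}$. Hence $\|\widetilde Q\|\le\sum_{n\ge1}e^{-n}<1$. For $\widetilde Q'$, reflect the height variable and repeat the argument with $\mu_i=0$ and $s_i=1$.
\end{proof}

On $\mathcal C(3,\pi/3)$ we have $\Re(v^2)=9+3r-r^2/2$. So $\Re(v^2)+3\Gamma|v|\le C_2$ there, for some $C_2>0$. We fix
\begin{equation}\label{E:lambda}
\lambda=\max\{C_1+1,\ C_2+2\}.
\end{equation}

\subsection{The Airy operators}

For $i,j\in\Z$, let $T_{ij}$ stand for any operator of the form
\[
T_{ij}=e^{\Lambda_{i+1}-\Lambda_j}\,T(a_j-a_{i+1},b),\qquad b\in\R,\quad|b|\le\Gamma|a_i-a_j|.
\]
By \eqref{E:GT}, the entries of $\widetilde G$ and $\widetilde G'$ are $s_iT_{ij}$ and $s_iT_{ji}$, up to unitary factors. Here $i$ labels the block of $Y$.

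\begin{lem}[Distant blocks]\label{L:far}
There is $n_0\ge2$ such that, with $\kappa=1/n_0$, we have $\|T_{ij}\|_1\le e^{-|i-j|}$ for $|i-j|>n_0$ and $t\in\D$.
\end{lem}

\begin{proof}
\emph{The case $j>i+n_0$.} Let $x=a_j-a_{i+1}\ge j-i-1$. Then $\Lambda_j-\Lambda_{i+1}\ge\lambda x$. By \eqref{E:slow}, $|b|\le\Gamma(x+\ell_i)\le3\Gamma x$. Using \eqref{E:Tbound} on $\mathcal C(3,\pi/3)$, we get
\[
\|T_{ij}\|_1\le Ce^{(C_2-\lambda)x}\le Ce^{-2(j-i-1)}.
\]
This is at most $e^{-(j-i)}$ if $n_0$ is large.

\emph{The case $j<i-n_0$.} Let $d=a_{i+1}-a_j=\sum_{k=j}^i\ell_k>n_0$. The smallest term of this sum is at most $d/n_0$. Since $\ell$ is $(1/n_0)$-Lipschitz, every term is at most $2d/n_0$. Hence
\[
\Lambda_{i+1}-\Lambda_j\le4\lambda d^3/n_0^2.
\]
Let $\beta=1/(2C_0)$ and assume $\beta n_0\ge3$. On $\mathcal C(\beta d,\pi/4)$ we have $\Re(v^2)\ge\beta^2d^2$. Also $|b||v|\le\Gamma d|v|\le\varepsilon|v|^3+Cd^{3/2}$. So \eqref{E:Tbound} gives
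\[
\|T_{ij}\|_1\le C\exp\big(-\tfrac12\beta^2d^3+4\lambda n_0^{-2}d^3+Cd^{3/2}\big).
\]
None of $C,\beta,\lambda$ depends on $n_0$. For large $n_0$ the bound is therefore at most $e^{-d}\le e^{-(i-j)}$.
\end{proof}

From now on $n_0$ and $\kappa$ are fixed. For a trace class operator $T$ with singular values $\sigma_k(T)$, write
\[
\Delta(T)=\sum_k\log(1+\sigma_k(T))\le\|T\|_1.
\]
This quantity is subadditive, see \eqref{E:SS}.

\begin{lem}[Nearby blocks]\label{L:near}
For $|i-j|\le n_0$ and $t\in\D$, we have $\|T_{ij}\|_1\le e^{C\ell_i^3}$ and $\Delta(T_{ij})\le C\ell_i^6$.
\end{lem}

\begin{proof}
Write $l=\ell_i$. By \eqref{E:slow}, all blocks between $I_i$ and $I_j$ have length comparable to $l$. So $|a_j-a_{i+1}|+|b|\le Cl$ and $|\Lambda_{i+1}-\Lambda_j|\le Cl^3$. By \eqref{E:cubic}, \eqref{E:T} and Young's inequality,
\[
T_{ij}=\int_{\mathcal C(5l,\pi/3)}m(v)\,e_v\otimes e_v\,\dx v,\qquad |m(v)|\le e^{Cl^3-3\varepsilon|v|^3}.
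\]
With \eqref{E:ev} this proves the first bound. It also shows that the part $|v|>C_3l$ of the integral has trace norm at most $1$, if $C_3$ is large.

Split the rest of the contour into a bounded number of segments of length at most $l$. Choose a point $v_*$ in each segment. On the disc $|v-v_*|\le2l$ we have $\Re v\ge3$, so $\|e_v\|\le e^{Cl^3}$ there. By Cauchy's estimates, the first $n$ terms of the Taylor series of $e_v$ at $v_*$ approximate $e_v$ on the segment with error at most $2^{1-n}e^{Cl^3}$.

On each segment, replace the first factor $e_v$ in the integral by this polynomial, with $n=\lceil C_4l^3\rceil$. If $C_4$ is large, the operator changes by at most $1$ in trace norm. The range of the new operator $T^0$ lies in the span of the Taylor coefficients, so its rank is at most $Cl^3$. Moreover $\|T_{ij}-T^0\|_1\le2$, and hence $\|T^0\|\le e^{Cl^3}$. Therefore
\[
\Delta(T_{ij})\le\Delta(T^0)+2\le Cl^3\log(1+e^{Cl^3})+2\le Cl^6.\qedhere
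\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:det}]
By \eqref{E:det2}, \eqref{E:SS} and Lemma~\ref{L:Q},
\[
\log|F(t)|\le\Delta(\widetilde G)+\Delta(\widetilde G')\le\sum_{i,j}\big(\Delta(s_iT_{ij})+\Delta(s_iT_{ji})\big).
\]
Here $i$ runs over the blocks meeting $Y$, and $j$ over those meeting $X$. For any $T$ we have $\Delta(s_iT)\le\min\{\Delta(T),s_i\|T\|_1\}$. Fix $i$. By Lemma~\ref{L:far}, the terms with $|i-j|>n_0$ add up to at most $Cs_i$. For the at most $2n_0+1$ other values of $j$, apply Lemma~\ref{L:near} and use that $\ell_j$ is comparable to $\ell_i$.
\end{proof}

\section{Proof of uniform analyticity}\label{S:an}

\subsection{A fixed barrier}\label{S:barrier}

We first record the bound at real times.

\begin{lem}\label{L:tail}
There are $r_0\ge1$ and $c_1>0$, depending only on $t_0$, with the following property. Let $[y_j-r_j,y_j+r_j]$ be finitely many disjoint intervals with all $r_j\ge r_0$. Then for $t\in\D\cap\R$,
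\[
\Pb\big(\cL(y_j,0;y_j,t)\le-r_j^2\text{ for all }j\big)\le\exp\Big(-c_1\sum_jr_j^6\Big).
\]
\end{lem}

\begin{proof}
In exponential LPP on $\Z^2$, let $u_j=\lfloor y_j(2N)^{2/3}\rfloor(1,-1)$ and $n=\lfloor Nt\rfloor$. By Theorem~\ref{A:DV} and the portmanteau theorem, the probability is at most
\[
\liminf_{N\to\infty}\Pb\big(L_{u_j+(1,1)\to u_j+(n,n)}<4n-r_j^2N^{1/3}\text{ for all }j\big).
\]
Restrict the $j$-th path to the strip of width $r_jN^{2/3}$ around the diagonal through $u_j$. This only lowers the passage times. The strips are disjoint, so the restricted times are independent. Apply Theorem~\ref{A:GH} to each of them with $w=r_jt^{-2/3}$ and $\theta=r_j^2t^{-1/3}$.
\end{proof}

Let $\psi(m)=\min\{1,e^{2m}\}$. For $h\in\UC$ and a barrier $g$, define
\[
m_k=\sup_{[k,k+1)}(h-g),\qquad \sS=\sum_{k\in\Z}\psi(m_k),\qquad \sN=\#\{k\in\Z:m_k>r_0^2\}.
\]

\begin{prop}\label{P:barrier}
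Given $t_0$ and $\Gamma$, there is $c_2>0$, and for each $\delta>0$ there is a disc $\D_\delta$ centered at $t_0$, such that the following holds. If $h\in\UC$, $g$ is $\Gamma$-Lipschitz and $\sS<\infty$, then $t\mapsto\Pb(h_t\le g)$ extends holomorphically to $\D_\delta$, with modulus at most $\exp(\delta\sS-c_2\sN)$.
\end{prop}

\begin{proof}
\emph{Finite sets.} We first prove the bound for the function $F$ in \eqref{E:F}, with $h=-\infty$ outside $Y$. For each $y\in Y$ with $r_y>r_0$, let $J_y=[y-r_y/\kappa,y+r_y/\kappa]$. Go through these intervals in order of decreasing length, and keep each one that is disjoint from those already kept. Let $Y_*$ be the set of centers of the kept intervals. Every $J_y$ then lies in the threefold dilate $3J_{y'}$ of some $y'\in Y_*$ with $r_{y'}\ge r_y$. Put
\[
V=\sum_{y\in Y_*}r_y^6.
\]

Each unit interval counted by $\sN$ meets some $3J_{y'}$ with $y'\in Y_*$. Hence $\sN\le CV$. Next, if $\ell(x)>r_0$, then by \eqref{E:ell} there is $y'\in Y_*$ with $x\in3J_{y'}$ and $\ell(x)\le r_{y'}$. Together with \eqref{E:slow}, this gives
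\[
\sum_{i:\,\ell_i>2r_0}\ell_i^6\le32\int_{\{\ell>r_0\}}\ell(x)^5\,\dx x\le CV.
\]
A unit interval meets at most two blocks, so $\sum_is_i\le2\sS$. In Proposition~\ref{P:det}, a block with $\ell_i\le2r_0$ contributes at most $Cs_i$. We conclude that
\[
\log|F|\le C_5(\sS+V)\quad\text{on }\D.
\]

Since $Y_*\subset X$, the event in \eqref{E:F} forces $\cL(y,0;y,t)\le-r_y^2$ for all $y\in Y_*$. Lemma~\ref{L:tail} gives $\log F\le-c_1V$ on $\D\cap\R$.

Choose $\eta>0$ with $\eta C_5\le\delta$ and $\eta(C_5+c_1)\le c_1/2$. By the two-constants theorem \eqref{E:two}, on a disc $\D_\delta$ that depends only on $t_0$ and $\eta$,
\[
\log|F|\le\eta C_5(\sS+V)-(1-\eta)c_1V\le\delta\sS-\tfrac12c_1V\le\delta\sS-c_2\sN.
\]
The constant $c_2$ does not depend on $\delta$.

\emph{General $h$.} Choose finite sets $Y_n\subset\{h>-\infty\}$ increasing to a set whose points $(y,h(y))$ are dense in the finite part of the graph of $h$ over each $[k,k+1)$. Choose increasing finite sets $X_n\supset Y_n$ with dense union. Since $\cL$ and $g$ are continuous, the corresponding probabilities $F_n(t)$ decrease to $\Pb(h_t\le g)$ for real $t$. Also $\sS_n\le\sS$ and $\sN_n\uparrow\sN$. Vitali's convergence theorem finishes the proof.
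\end{proof}

\subsection{The functional $Z$}

For $h\in\UC$, put $\alpha_k=\sup_{[k,k+1)}(h-\rho)$. The $i$-th term of $Z(h)$ lies between $e^{\alpha_i-1}$ and $\sum_ke^{\alpha_k+1-|k-i|}$. Hence
\begin{equation}\label{E:Zalpha}
c\sum_ke^{\alpha_k}\le Z(h)\le C\sum_ke^{\alpha_k}.
\end{equation}

\begin{lem}\label{L:Z}
For each $T>0$ there is $C=C(T,\gamma)$ such that, for all $h\in\UC$ and $0<t\le T$,
\begin{equation}\label{E:Zmom}
\E\,Z(h_t)\le CZ(h),\qquad \E\,[1/Z(h_t)]\le C/Z(h).
\end{equation}
In particular, $Z(h_t)=\infty$ almost surely if $Z(h)=\infty$. If $Z(h)<\infty$ and $g\in\mathcal G$, then almost surely $Z(h_t)\to Z(h)$ and $\sup(h_t-g)\to\sup(h-g)$ as $t\downarrow0$.
\end{lem}

\begin{proof}
Let $f$ be $a$-Lipschitz and put $m_k^f=\sup_{[k,k+1)}(h-f)$. By \eqref{E:Theta},
\begin{equation}\label{E:sand}
\sup_k\big(m_k^f-t^{1/4}\Theta_k\big)\le\sup(h_t-f)\le\sup_k\big(m_k^f+t^{1/4}\Theta_k\big).
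\end{equation}
Take $f=\rho+|\cdot-i|$. For all $t\le T$, the $i$-th term of $Z(h_t)$ then lies between
\[
e^{\alpha_i-1-T^{1/4}\Theta_i}\qquad\text{and}\qquad\sum_ke^{\alpha_k+1-|k-i|+T^{1/4}\Theta_k}.
\]
The upper bound and \eqref{E:Zalpha} give the first inequality in \eqref{E:Zmom}. The lower bound and the convexity of $x\mapsto1/x$ give $\E[1/Z(h_t)]\le C/\sum_{|i|\le n}e^{\alpha_i}$ for every $n$. Letting $n\to\infty$ gives the second inequality.

If $\sum_ke^{m_k^f}<\infty$, then $\sum_ke^{m_k^f+T^{1/4}\Theta_k}$ has finite mean, so its terms tend to zero almost surely. Then \eqref{E:sand} shows that $\sup(h_t-f)\to\sup(h-f)$ as $t\downarrow 0$. When $Z(h)<\infty$, this applies to $f=g$ and to each $f=\rho+|\cdot-i|$. Dominated convergence in $i$ gives $Z(h_t)\to Z(h)$.
\end{proof}

\subsection{A random barrier}\label{S:random}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
If $Z(h)=\infty$, the function vanishes by Lemma~\ref{L:Z}. So assume $Z(h)<\infty$, and put
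\[
q_k=\min\{1,e^{\alpha_k}\},\qquad q=\sum_kq_k<\infty.
\]
Let $(\xi_i)_{i\in\Z}$ be independent Gumbel variables, with $\Pb(\xi_i\le a)=\exp(-e^{-a})$. Define
\[
g_\xi(x)=\min\Big\{g(x),\ \inf_{i\in\Z}\big(\rho(x)+|x-i|-\xi_i\big)\Big\}.
\]
Almost surely $g_\xi$ is finite and $\Gamma$-Lipschitz, where $\Gamma$ depends only on $g$ and $\gamma$. By independence, $\Pb_\xi(f\le g_\xi)=\Phi_g(f)$ for every $f\in\UC$. Thus
\begin{equation}\label{E:avg}
\E\,\Phi_g(h_t)=\E_\xi\big[\Pb(h_t\le g_\xi)\big].
\end{equation}
Let $m_k$, $\sS$ and $\sN$ refer to the barrier $g_\xi$. We estimate $\sN$ from below and $\sS$ from above, with constants that do not depend on $h$.

\emph{The bound for $\sN$.} We have $m_k\ge\alpha_k+\xi_k-1$. The events $\{\alpha_k+\xi_k-1>r_0^2\}$ are independent, and the $k$-th has probability at least $cq_k$. Hence there is $c_3>0$ such that
\begin{equation}\label{E:N}
\E_\xi\,e^{-2c_2\sN}\le e^{-c_3q}.
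\end{equation}

\emph{The bound for $\sS$.} Put $\psi_{ik}=\psi(\alpha_k+1+\xi_i-|i-k|)$. Since $g\ge\rho-C$, we have $\psi(m_k)\le Cq_k+\sum_i\psi_{ik}$. If $\alpha_k>0$, we use instead $\psi(m_k)\le1=q_k$. So
\[
\sS\le Cq+\sum_iR_i,\qquad R_i=\sum_{k:\,\alpha_k\le0}\psi_{ik},
\]
and the $R_i$ are independent. The density of $\xi_i$ is at most $e^{-x}$, and $\int\psi(m)e^{-m}\dx m=2$. Therefore
\[
\E_\xi\,\psi_{ik}\le2e\,q_ke^{-|i-k|}\quad\text{if }\alpha_k\le0.
\]
Let $\delta\le1/8$. Order the terms of $R_i$ by increasing $|i-k|$, so that at most $2|i-k|$ terms come before the one with index $k$. A telescoping sum gives
\[
e^{2\delta R_i}-1\le\sum_{k:\,\alpha_k\le0}(e^{2\delta\psi_{ik}}-1)e^{4\delta|i-k|}\le4\delta\sum_{k:\,\alpha_k\le0}\psi_{ik}\,e^{|i-k|/2}.
\]
Take expectations and multiply over $i$. This yields
\begin{equation}\label{E:S}
\E_\xi\,e^{2\delta\sS}\le e^{C_6\delta q},
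\end{equation}
where $C_6$ does not depend on $\delta$. In particular, $\sS<\infty$ almost surely.

Choose $\delta=\min\{1/8,c_3/C_6\}$. By \eqref{E:N}, \eqref{E:S} and the Cauchy--Schwarz inequality,
\[
\E_\xi\,e^{\delta\sS-c_2\sN}\le1.
\]
Proposition~\ref{P:barrier} extends the integrand in \eqref{E:avg} to $\D_\delta$. The extension is measurable in $\xi$, because its Taylor coefficients at $t_0$ are limits of real difference quotients. Its expectation is holomorphic on $\D_\delta$ and bounded by $1$.
\end{proof}

\section{Proof of backward uniqueness}\label{S:BU}

We fix $\gamma$ and write $\Omega_\gamma=\{h\in\UC:Z(h)<\infty\}$. These sets increase to $\UC$ as $\gamma\to\infty$.

\begin{lem}\label{L:pi}
A finite measure on $\Omega_\gamma$ is determined by its values on the sets $\{h\le g\}$, $g\in\mathcal G$.
\end{lem}

\begin{proof}
These sets are closed under intersection. On $\Omega_\gamma$ the function $h-\rho$ is bounded above, so the sets $\{h\le\rho+n\}$ increase to $\Omega_\gamma$. Let $K$ be a compact interval and $a\in\R$. For $n>\gamma$, the function
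\[
g_n=\min\{\rho+n,\ a-1/n+n\operatorname{dist}(\cdot,K)\}
\]
belongs to $\mathcal G$. By upper semicontinuity, $\{\sup_Kh<a\}=\bigcup_n\{h\le g_n\}$ within $\Omega_\gamma$. So the sets $\{h\le g\}$ generate the Borel $\sigma$-algebra, and Dynkin's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Let $\nu$ and $\nu'$ be the laws of $h$ and $h'$. Denote by $t_*$ the time in the hypothesis.

\emph{Part (i).} Fix $g\in\mathcal G$. By the Markov property,
\begin{equation}\label{E:eq}
\E\,\Phi_g(h_t)=\E\,\Phi_g(h_t')
\end{equation}
for $t\ge t_*$. The disc and the bound in Theorem~\ref{thm:an} do not depend on the initial condition. So we may integrate over it, and both sides of \eqref{E:eq} are real analytic on $(0,\infty)$. Hence \eqref{E:eq} holds for all $t>0$.

For all but countably many $r$, the event $\{\sup(h-g)=r\}$ is null for both $\nu$ and $\nu'$. For such $r$, apply \eqref{E:eq} to $g+r$ and let $t\downarrow0$. Lemma~\ref{L:Z} gives $\int\Phi_{g+r}\,\dx\nu=\int\Phi_{g+r}\,\dx\nu'$. Letting $r\downarrow0$, we get
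\[
\int\one_{\{h\le g\}}e^{-Z}\,\dx\nu=\int\one_{\{h\le g\}}e^{-Z}\,\dx\nu'\quad\text{for all }g\in\mathcal G.
\]
By Lemma~\ref{L:pi}, $e^{-Z}\nu=e^{-Z}\nu'$. So $\nu=\nu'$ on $\Omega_\gamma$. Now let $\gamma\to\infty$.

\emph{Part (ii).} For $g\in\mathcal G$, let
\[
\Psi_g(f)=\Phi_{+\infty}(f)-\Phi_g(f)=\one_{\{f\not\le g\}}e^{-Z(f)},\qquad \overline\Psi_g(f)=\int_\R\Psi_g(f+r)\,\dx r.
\]
If $f\not\le g$, then $Z(f)\ge c$. Hence $\Psi_g\le C\zeta$, where $\zeta=\min\{Z,1/Z\}$. By \eqref{E:Zmom}, for deterministic $f\in\UC$ and $0<t\le T$,
\begin{equation}\label{E:zeta}
0\le\E\,\Psi_g(f_t)\le C\zeta(f).
\end{equation}
By Theorem~\ref{thm:an}, this function of $t$ extends to a fixed disc around any $t_0>0$, with modulus at most $2$. By \eqref{E:zeta} and \eqref{E:two}, its modulus is at most $C\zeta(f)^{1/2}$ on a smaller fixed disc. Since $Z(f+r)=e^rZ(f)$, we have $\int\zeta(f+r)^{1/2}\dx r\le4$. So $\E\,\overline\Psi_g(f_t)$ extends holomorphically to the smaller disc, with a bound that does not depend on $f$.

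The functional $\overline\Psi_g$ is invariant under adding constants. The hypothesis and the Markov property therefore give $\E\,\overline\Psi_g(h_t)=\E\,\overline\Psi_g(h'_t)$ for $t\ge t_*$. By analyticity, this holds for all $t>0$.

For fixed $f$, Lemma~\ref{L:Z} gives $\E\,\Psi_g(f_t+r)\to\Psi_g(f+r)$ as $t\downarrow0$, for all $r$ with at most one exception. Dominated convergence, justified by \eqref{E:zeta}, now yields
\[
\int\Psi_g\,\dx\bar\nu=\int\Psi_g\,\dx\bar\nu'<\infty.
\]
Here $\bar\nu(A)=\int\Pb(h+r\in A)\,\dx r$, and $\bar\nu'$ is defined likewise.

Let $U_n=\{f:f\not\le\rho-n\}$. The restrictions of $e^{-Z}\bar\nu$ and $e^{-Z}\bar\nu'$ to $U_n$ are finite, and
\[
\one_{U_n}\one_{\{f\le g\}}e^{-Z}=\Psi_{\min\{g,\rho-n\}}-\Psi_g.
\]
By Lemma~\ref{L:pi}, the two restrictions agree. Letting $n\to\infty$ and then $\gamma\to\infty$ gives $\bar\nu=\bar\nu'$. Finally, if $A$ is invariant under adding constants, then
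\[
\nu(A)=\bar\nu\big(A\cap\{f:0\le\sup\nolimits_x(f(x)-x^2)<1\}\big).
\]
The same formula holds for $\nu'$, so $\nu(A)=\nu'(A)$.
\end{proof}

\section{Proof of the continuity theorem}\label{S:cont}

For $y=i/c_N^2$ with $i\neq0$, define
\[
\cL_N(y,x)=\frac{L_{p_i\to(N+x(2N)^{2/3},\,N-x(2N)^{2/3})}-4N+2|i|}{(16N)^{1/3}}.
\]
Then $H_N(x)=\max_y\{f_N(y)+\cL_N(y,x)\}$, where $y$ runs over these lattice points. By Theorem~\ref{A:DV}, in a suitable coupling $\cL_N(y,x)-\cL(y,0;x,1)\to0$ uniformly on bounded sets.

We also use the standard path crossing inequality: for $y<y'$ and $x<x'$,
\begin{equation}\label{E:quad}
\cL_N(y,x)+\cL_N(y',x')\ge\cL_N(y,x')+\cL_N(y',x).
\end{equation}
Indeed, if the right-hand side is finite, its two geodesics meet and can be exchanged at a common vertex.

Suppose that $f_N$ converges in law, along a subsequence, to some random $f\in\overline\UC$. By Skorokhod's theorem and independence, we may assume that $f_N$ and $\cL_N$ both converge almost surely. Define $f_1(x)\in[-\infty,\infty]$ by \eqref{E:var}. Hypograph convergence gives
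\begin{equation}\label{E:hypo}
\sup_{|y|<R}\{f(y)+\cL(y,0;x,1)\}\le\liminf_NH_N^R(x)\le\limsup_NH_N^R(x)\le f_1(x).
\end{equation}
Consequently, along the subsequence,
\begin{equation}\label{E:conv}
\text{\eqref{E:exit} implies that }H_N(x)\to f_1(x)\text{ in probability in }[-\infty,\infty],\text{ for each }x.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
\emph{Part (i).} We first prove \eqref{E:exit}. Let $y_R$ be the largest lattice point not exceeding $R$. Suppose that $H_N(x)$ is finite and attained at some $y>R$. By \eqref{E:quad},
\[
H_N(x+1)-H_N(x)\ge\cL_N(y,x+1)-\cL_N(y,x)\ge\cL_N(y_R,x+1)-\cL_N(y_R,x).
\]
The left-hand side converges in law to $X(x+1)-X(x)$. The right-hand side converges in law to $2(R-x)-1$ plus a difference of two GUE Tracy--Widom variables. So the probability of this event vanishes when $N\to\infty$ and then $R\to\infty$. A maximizer $y<-R$ is excluded in the same way, using $x-1$. This proves \eqref{E:exit}.

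Since $\overline\UC$ is compact, the laws of $f_N$ are tight. Let $f$ be any subsequential limit. By \eqref{E:conv}, $f_1$ has the finite-dimensional distributions of $X$. In particular, $f_1(0)$ is finite, so $f\not\equiv-\infty$. Moreover, for $k\in\Z$,
\[
\sup_{[k,k+1]}f\le f_1(k)-\inf_{y\in[k,k+1]}\cL(y,0;k,1).
\]
By the growth assumption on $X$ and Theorem~\ref{A:DOV}, the right-hand side is at most a random constant times $1+|k|$. Thus $f\in\UC$ almost surely.

The function $f_1$ is then continuous, so its law is fixed by its finite-dimensional distributions. By Theorem~\ref{thm:BU}(i), all subsequential limits $f$ have the same law. Hence $f_N$ converges.

\emph{Part (ii).} Under \eqref{E:exit}, the claim is \eqref{E:conv}. It remains to derive \eqref{E:exit} from \eqref{E:growth}.

Fix $a>0$. Consider the auxiliary boundary made of one row and one column of independent exponential weights with rate $1/2-a(16N)^{-1/3}$. Its rescaled passage time $\max_y\{\tilde f_N(y)+\cL_N(y,x)\}$ is tight, by Theorem~\ref{A:EFL}. On each half-line, $\tilde f_N$ is a random walk with drift at least $2a$ and bounded variance per unit of $|y|$. Kolmogorov's inequality on dyadic ranges shows that $\inf_y\{\tilde f_N(y)-a|y|\}$, taken over lattice points, is tight. Therefore
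\[
\max_y\{\cL_N(y,x)+a|y|\}\quad\text{is bounded above in probability, for every }a>0.
\]
Together with \eqref{E:growth}, this shows that $\max_{|y|>R}\{f_N(y)+\cL_N(y,x)\}$ tends to $-\infty$ in probability when $N\to\infty$ and then $R\to\infty$. Since $h\not\equiv-\infty$, the first inequality in \eqref{E:hypo} now gives \eqref{E:exit}.
\end{proof}

Corollary~\ref{cor:domain} follows directly from Theorems~\ref{thm:cont} and~\ref{thm:BU}(i).

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
If the boundary does not depend on $N$, then
\[
f_M(y)=(c_N/c_M)\,f_N\big((c_M/c_N)^2y\big).
\]
Let $M,N\to\infty$ with $c_M/c_N\to a$. It follows that the limit $h$ in Theorem~\ref{thm:cont}(i) is self-similar.

Conversely, let $h\in\UC$ be self-similar. For $i\ge1$, let $K_i=[i-1,i]$ and $K_{-i}=-K_i$. Define $b(i)=2|i|+\sqrt2\sup_{K_i}h$ for $i\ne0$. Since $(16N)^{1/3}=\sqrt2c_N$, the function $f_N$ has the same law as $i/c_N^2\mapsto\sup_{K_i/c_N^2}h$. This satisfies \eqref{E:growth} and converges to $h$ in the hypograph topology. So $H_N$ converges to $h_1$. The map is injective by Theorem~\ref{thm:BU}(i).
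\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:TASEP}]
Every sequence $\epsilon\to0$ has a subsequence along which $h_0^\epsilon$ and $\sup_yh_0^\epsilon(y)/(1+|y|)$ converge jointly in law. The limit $h$ of $h^\epsilon_0$ lies in $\UC$, because it obeys a linear bound and $h(0)\ge0$. By Skorokhod's theorem and Theorem~\ref{A:TASEP}, $h_1^\epsilon$ converges to $h_1$ along the subsequence. By Theorem~\ref{thm:BU}(i), the law of $h_1$ is the same for all such subsequences if and only if the law of $h$ is.
\end{proof}

\appendix
\section{Some known results}\label{A}

\begin{thm}[\cite{MQR21}; see also Section 1.1 of \cite{QR22}]\label{A:MQR}
Let $F$ be as in \eqref{E:F} with $t>0$, and let $A_x$ be as in \eqref{E:A}. Take $y_-<\min Y$ and $y_+>\max Y$. Let $P^{\rm hit}(z,z')$ be the transition density, from time $y_-$ to time $y_+$, of a Brownian motion with kernel $p_s$ on the event that it lies at or below $h(y)$ at some $y\in Y$. Then $F(t)=\det(I-K)$ on $\mathcal H_X$, where
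\[
K(x,w;x',w')=-\one_{x<x'}\,p_{x'-x}(w-w')+\iint A_{y_--x}(w-z)P^{\rm hit}(z,z')A_{x'-y_+}(w'-z')\,\dx z\,\dx z'.
\]
Both terms are trace class after conjugation by the multiplier $(1+w^2)^{2m}$ at the $m$-th smallest point of $X$.
\end{thm}

\begin{thm}[Theorem 3.8 of \cite{MQR21}]\label{A:TASEP}
Suppose that deterministic rescaled TASEP initial data obey a common bound $C(1+|x|)$ and converge to $h\in\UC$ in the hypograph topology. Then the rescaled height function at time $1$ converges to $h_1$ in finite-dimensional distributions.
\end{thm}

\begin{thm}[\cite{DV21}]\label{A:DV}
In exponential LPP on $\Z^2$, let $u_N(x,t)$ be the point $(Nt+x(2N)^{2/3},Nt-x(2N)^{2/3})$, rounded down. There is a coupling in which, almost surely,
\[
(16N)^{-1/3}\big(L_{u_N(y,s)\to u_N(x,t)}-4N(t-s)\big)\to\cL(y,s;x,t)
\]
uniformly on compact subsets of $\{s<t\}$.
\end{thm}

\begin{thm}[Theorem 5 of \cite{GH23}]\label{A:GH}
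There are $c,\theta_0>0$ such that the following holds for $w\ge1$, $\theta\ge\theta_0$ and all large $n$. Let $L^w_n$ be the exponential passage time from $(1,1)$ to $(n,n)$ over paths in the strip of width $wn^{2/3}$ around the diagonal. Then
\[
\Pb\big(L_n^w\le4n-\theta n^{1/3}\big)\le\exp\big(-c\min\{w\theta^{5/2},\theta^3\}\big).
\]
\end{thm}

\begin{thm}[A case of Theorem 2.4 of \cite{EFL25}]\label{A:EFL}
Fix $a,x\in\R$. Suppose the boundary consists of one row and one column of independent exponential weights with rate $1/2-a(16N)^{-1/3}$, with weight zero at the corner. Then $H_N(x)$ converges in law.
\end{thm}

\begin{thm}[Corollary 10.7 of \cite{DOV22}]\label{A:DOV}
There is a random variable $\Xi$ with $\Pb(\Xi>m)\le Ce^{-cm^{3/2}}$ such that, for all $u=(y,0;x,t)$ with $t>0$,
\[
\Big|\cL(u)+\frac{(x-y)^2}t\Big|\le\Xi\,t^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)}t\Big)\log^{2/3}(\|u\|+2).
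\]
\end{thm}

We use the following consequence. Fix $a,T>0$. Apply the theorem to the landscape translated by $k\in\Z$, and call the resulting variable $\Xi_k$. For $y\in[k,k+1]$ and $t\le T$, the bound is at most $C\Xi_kt^{1/4}(1+|x-y|^{1/2})$. Put $\Theta_k=C(1+\Xi_k^{4/3})$ with $C=C(a,T)$ large. Young's inequality gives
\begin{equation}\label{E:Theta}
\cL(y,0;x,t)\le t^{1/4}\Theta_k-a|x-y|,\qquad\cL(y,0;y,t)\ge-t^{1/4}\Theta_k
\end{equation}
for all $y\in[k,k+1]$, $x\in\R$ and $0<t\le T$. The $\Theta_k$ are identically distributed and have all exponential moments.

For trace class operators $T$ and $T'$,
\begin{equation}\label{E:SS}
\Delta(T+T')\le\Delta(T)+\Delta(T'),\qquad\log|\det(I-TT')|\le\Delta(T)+\Delta(T').
\end{equation}
The first inequality is proved in \cite{SS75}. The second follows from the inequalities of Weyl and Horn \cite{Sim05}, which give $|\det(I-TT')|\le\prod_k(1+\sigma_k(T)\sigma_k(T'))$.

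Finally, we recall the two-constants theorem. Let $F$ be holomorphic on a disc with real center. Suppose that $\log|F|\le M_1$ on the disc and $\log|F|\le M_0\le M_1$ on its real diameter. Then, for $0<\eta<1$,
\begin{equation}\label{E:two}
\log|F|\le\eta M_1+(1-\eta)M_0
\end{equation}
on the concentric disc whose radius is smaller by the factor $\tan(\pi\eta/4)$.

\end{document}
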